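\documentclass[11pt,reqno]{amsart}

\usepackage[a4paper,margin=1.08in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage{enumitem}
\usepackage{booktabs}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\ba}{\mathbf a}
\newcommand{\bx}{\mathbf x}
\newcommand{\dd}{\mathsf d}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\bdot}{\boldsymbol{\cdot}}

\title[Pairs of diagonal forms]{Artin's conjecture for pairs of diagonal forms of equal degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be a prime, and let $\Gamma_p^*(R,k)$ be the least number of variables which forces every system of $R$ diagonal forms of degree $k$ over $\Q_p$ to have a nontrivial zero. We prove that
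\[
\Gamma_p^*(2,k)\le 2k^2+1
\]
for every prime $p$ and every degree $k$. This is Artin's conjecture for pairs of diagonal forms, which had remained open for $p=2$. For an arbitrary number of forms we obtain the conjectured bound
\[
\Gamma_p^*(R,k)\le Rk^2+1
\]
unless $p=2$ and $k\in\{2,4,8\}$. Pairs of degree $4$ and $8$ are treated by group algebra arguments on subsequence sums in $2$-groups of rank two. The general bound comes from a $p$-adic estimate for a randomly twisted character sum.
\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime, let $R,k,s$ be positive integers, and let $\ba_1,\ldots,\ba_s\in\Q_p^R$. The vector equation
\begin{equation}\label{eq:system}
\ba_1x_1^k+\cdots+\ba_sx_s^k=0
\end{equation}
is a system of $R$ diagonal (or additive) equations of degree $k$. A solution $\bx\in\Q_p^s$ is called nontrivial if $\bx\ne0$. We write $\Gamma_p^*(R,k)$ for the least $s$ such that every system \eqref{eq:system} has a nontrivial solution. Artin conjectured that a system of forms over $\Q_p$ has a nontrivial zero once the number of variables exceeds the sum of the squares of the degrees. This is false for general forms \cite{Terjanian}, and even for two diagonal forms of different degrees \cite{Wooley}. For diagonal forms of equal degree it reads as follows.

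\begin{conjecture}\label{conj:artin}
For all $p$, $R$ and $k$,
\[
\Gamma_p^*(R,k)\le Rk^2+1.
\]
\end{conjecture}

In 1963, Davenport and Lewis \cite{DL63} proved the case $R=1$, and showed that the bound is attained when $k=p-1$. For arbitrary $R$ there are bounds of order $Rk^3\log(Rk)$, due to Low, Pitman and Wolff \cite{LPW}, and of order $R^2k^2$, due to Knapp \cite{Knapp}; see also \cite{BG1,Skinner}.

The case $R=2$ has received the most attention. Davenport and Lewis \cite{DL69} settled it for odd $k$, and the case $k=2$ is contained in a theorem of Dem'yanov \cite{Demyanov}. Br\"udern and Godinho \cite{BG2} proved it unless $k=p^\tau(p-1)$, or $p=2$ and $k=3\cdot2^\tau$, with $\tau\ge1$. The degree $6$ was treated by Godinho, Knapp and Rodrigues \cite{GKR}, the prime $3$ by Godinho and Ventura \cite{GV}, and all primes $p\ge5$ by Kaesberg \cite{Kaesberg}. For $p=2$, Kr\"anzlein proved the conjecture for $k=2^\tau$ with $\tau\ge16$, and that argument extends to $k=3\cdot2^\tau$ in the same range (see \cite[Section 1]{Kaesberg}). This leaves
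\[
p=2,\qquad k\in\{2^\tau,\,3\cdot2^\tau\},\qquad 2\le\tau\le15.
\]
Here \cite{BG2} gives the bounds $8k^2$ and $\frac83k^2$, respectively, and Poehler proved that $\Gamma_2^*(2,4)\le49$ (see again \cite{Kaesberg}).

In this paper, we prove Conjecture~\ref{conj:artin} for $R=2$ without exception. The hardest degrees are $4$ and $8$. In degree $4$ there is very little room, since two copies of $x_1^4+\cdots+x_{15}^4$ in disjoint sets of variables show that $\Gamma_2^*(2,4)\ge31$.

\begin{theorem}\label{thm:small}
One has
\[
\Gamma_2^*(2,4)\le33
\quad\text{and}\quad
\Gamma_2^*(2,8)\le129.
\]
\end{theorem}

In the other open degrees our argument applies to any number of forms.

\begin{theorem}\label{thm:general}
Suppose that $p$ is odd or that $k\notin\{2,4,8\}$. Then, for every $R\ge1$,
\[
\Gamma_p^*(R,k)\le Rk^2+1.
\]
\end{theorem}

Together with Dem'yanov's theorem, these two results settle the problem for pairs.

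\begin{theorem}\label{thm:pairs}
For every prime $p$ and every $k\ge1$, any two diagonal forms of degree $k$ over $\Q_p$ in more than $2k^2$ variables have a common nontrivial zero.
\end{theorem}

We do not settle Conjecture~\ref{conj:artin} for $R\ge3$, $p=2$ and $k\in\{2,4,8\}$.

The proof of Theorem~\ref{thm:small} starts from the normalization of Davenport and Lewis \cite{DL69}, and one step uses their contraction of variables in pairs. Its main ingredient is a bound for the length of a sequence, over a $2$-group of rank two, whose set of subsequence sums has trivial stabilizer. We prove this bound with Olson's group algebra method \cite{Olson}, which was applied to additive bases by Peng \cite{Peng} and by Alon, Linial and Meshulam \cite{ALM}. The proof of Theorem~\ref{thm:general} draws on two classical ideas: the $p$-adic estimation of character sums, as in the work of Ax \cite{Ax}, and the twisting of group algebra products by roots of unity, due to van Emde Boas and Kruyswijk \cite{EBK}. In our argument the twist is random and is allowed to depend on the character. This takes the place of the usual search for a nonsingular solution of a congruence.

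Section~\ref{sec:prelim} contains the notation and the auxiliary lemmas. Theorem~\ref{thm:small} is proved in Section~\ref{sec:small}, and Theorems~\ref{thm:general} and \ref{thm:pairs} in Section~\ref{sec:general}.

\section{Notation and preliminary results}\label{sec:prelim}

We denote by $v$ the valuation on $\overline{\Q}_p$ with $v(p)=1$, and put $|x|_p=p^{-v(x)}$. Let $\tau=v(k)$, and set
\[
q=\begin{cases}
2^{\tau+2},&\text{if $p=2$ and $\tau\ge1$},\\
p^{\tau+1},&\text{otherwise}.
\end{cases}
\]
The following form of Hensel's lemma is standard (see \cite{DL63}).

\begin{lemma}\label{lem:powers}
For $j\ge0$, every element of $p^{kj}(1+q\Z_p)$ is a $k$-th power in $\Z_p$.
\end{lemma}

For quadratic forms we quote the next theorem \cite{Demyanov}; another proof is in \cite{BLM}.

\begin{theorem}[Dem'yanov]\label{thm:demyanov}
Any two quadratic forms over $\Q_p$ in at least nine variables have a common nontrivial zero.
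\end{theorem}

We need the normalization of \cite{DL69} for arbitrary sublattices, so we include its proof.

\begin{lemma}\label{lem:normal}
Let $p=2$, $R=2$, $s=2k^2+1$ and $L=\Z_2^2$. To show that every system \eqref{eq:system} has a nontrivial solution, it suffices to treat those with $\ba_1,\ldots,\ba_s\in L$ and
\begin{equation}\label{eq:normal}
\#\{i:\ba_i\notin L'\}\ge k\ell+1
\end{equation}
for every subgroup $L'\supset2^kL$ of index $2^\ell>1$ in $L$.
\end{lemma}

\begin{proof}
The set $\Z_2^s\setminus2\Z_2^s$ is compact, so the systems with a nontrivial solution form a closed set. We may therefore assume that $\vartheta=\prod_{i<j}\det(\ba_i,\ba_j)\ne0$. Solubility is unaffected if one $\ba_i$ is multiplied by a power of $2^k$, or if an element of $\mathrm{GL}_2(\Q_2)$ is applied to all of them. Among the systems so obtained with all $\ba_i\in L$, choose one for which $v(\vartheta)$ is minimal.

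Suppose that exactly $n$ of the $\ba_i$ lie outside $L'$. Multiply these by $2^k$, and then apply a linear map taking $L'$ onto $L$. The new vectors lie in $L$, and $v(\vartheta)$ changes by $kn(s-1)-\ell\binom s2$. Hence $n\ge\ell s/(2k)>k\ell$.
\end{proof}

Let $G$ be a finite abelian group, and let $C_n$ denote a cyclic group of order $n$. A sequence $S=g_1\bdot\ldots\bdot g_t$ over $G$ has length $|S|=t$ and sum $\sigma(S)$. We write $T\mid S$ if $T$ is a subsequence of $S$, and $S_H$ for the subsequence of all terms in a subgroup $H$. Put
\[
\Sigma(S)=\{\sigma(T):T\mid S\},
\]
where the empty subsequence is allowed. The sequence $S$ is zero-sum free if $\sigma(T)\ne0$ for every nonempty $T\mid S$.

The stabilizer of $\Sigma(S)$ is the subgroup $\{g:g+\Sigma(S)=\Sigma(S)\}$. It is contained in $\Sigma(S)$. We call $S$ \emph{reduced} if its terms are nonzero and this stabilizer is trivial. If $S=T\bdot T'$, then $\Sigma(S)=\Sigma(T)+\Sigma(T')$. Hence every subsequence of a reduced sequence is reduced, and a reduced sequence has no term of order $2$. If $S$ is arbitrary and $K$ is the stabilizer of $\Sigma(S)$, then the images in $G/K$ of the terms outside $K$ form a reduced sequence.

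Now let $Q=C_n\oplus C_m$, where $n\ge m\ge1$ are powers of $2$, and put $\dd(Q)=n+m-2$. We write elements of the group algebra $\F_2[Q]$ as $\sum_gc_gX^g$, denote the augmentation ideal by $I$, and set
\[
N_Q=\sum_{g\in Q}X^g,
\qquad
\Pi(g_1\bdot\ldots\bdot g_t)=\prod_{i=1}^t(1+X^{g_i}).
\]
The support of $\Pi(S)$ lies in $\Sigma(S)$. A basis $e_1,e_2$ of $Q$ gives an isomorphism $\F_2[Q]\cong\F_2[x,y]/(x^n,y^m)$, with $x=1+X^{e_1}$, $y=1+X^{e_2}$ and $I=(x,y)$. Consequently
\begin{equation}\label{eq:olson}
I^{\dd(Q)+1}=0,
\qquad
N_Q=x^{n-1}y^{m-1},
\qquad
1+X^g\in I^{2^j}\quad(g\in2^jQ).
\end{equation}
For $0\ne P\in\F_2[Q]$ define
\[
\deg P=\max\{j:I^jP\ne0\}.
\]
Thus $\deg P=0$ only for $P=N_Q$. Multiplication by $1+X^g$ either annihilates $P$ or lowers its degree. If $P\in I^w$, then $\deg P\le\dd(Q)-w$. We call $P$ \emph{$K$-invariant} if $X^gP=P$ for all $g$ in the subgroup $K$. The $K$-invariant elements are the multiples of $N_K$, and they form a module isomorphic to $\F_2[Q/K]$. Hence
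\begin{equation}\label{eq:invariant}
\deg P\le\dd(Q/K)\qquad\text{if $P$ is $K$-invariant}.
\end{equation}
We say that a sequence $B$ \emph{completes} $P$ if $P\,\Pi(B')=N_Q$ for some $B'\mid B$. If $B$ completes $\Pi(U)$, then $\Sigma(U\bdot B)=Q$.

Suppose that $m\ge2$. Then $Q$ has three subgroups of index $2$. An element $b\notin2Q$ is called \emph{primitive}. It lies in exactly one of these subgroups, namely $M(b)=\langle b\rangle+2Q$, and $Q/\langle b\rangle$ is cyclic. Two primitive elements $b,b'$ with $M(b)\ne M(b')$ generate $Q$, and we call them a \emph{generating pair}.

\begin{lemma}\label{lem:complete}
Let $m\ge2$, let $0\ne P\in\F_2[Q]$, and let $B$ be a sequence of primitive elements.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $|B|\ge2t$ and $B$ has at least $t$ terms outside each subgroup of index $2$, then $B$ contains $t$ disjoint generating pairs.
\item If $B$ contains $\deg P$ disjoint generating pairs, then $B$ completes $P$.
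\item Suppose that $P$ is $\langle b\rangle$-invariant, where $b$ is primitive, and put $c=|Q/\langle b\rangle|$. If $B$ has at least $\deg P$ terms outside $\langle b\rangle$ and at least $c/2-1$ terms outside $M(b)$, then $B$ completes $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If some subgroup of index $2$ contains $t$ terms, match them with $t$ terms outside it. Otherwise list $2t$ terms, grouped by subgroup, and match the $i$th with the $(i+t)$th.

(ii) If $P\ne N_Q$, then every generating pair has a member $g$ with $(1+X^g)P\ne0$. Now use induction on $\deg P$.

(iii) Identify $\F_2[Q/\langle b\rangle]$ with $\F_2[x]/(x^c)$. Then $P$ corresponds to a unit times $x^{c-1-\deg P}$. For $g\notin\langle b\rangle$, the element $1+X^g$ acts as a unit times $x^{w(g)}$, where $w(g)$ is the index of $\langle b,g\rangle$ in $Q$. Here $1\le w(g)\le c/2$, and $w(g)=1$ if $g\notin M(b)$. At least $c/2-1$ of these weights equal $1$, so every integer between $0$ and the total weight is a sum of some of the weights. In particular this holds for $\deg P$.
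\end{proof}

We end the section with a remark on short zero-sum free subsequences.

\begin{lemma}\label{lem:free}
Let $V$ be a sequence over a finite abelian group, all of whose terms have order at least $4$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $|V|\ge3$, then $V$ has a zero-sum free subsequence of length $2$.
\item If $|V|\ge9$, or if $|V|\ge5$ and the group is $C_4^2$, then $V$ has a zero-sum free subsequence of length $3$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $a+b=a+c=b+c=0$, then $2a=0$. This proves (i).

Let $|V|\ge9$, and take a zero-sum free subsequence $a\bdot b$. If it cannot be extended, then all other terms lie in $\{-a,-b,-a-b\}$. Three of them are equal, and these three form a zero-sum free sequence.

Finally, consider five terms of order $4$ in $G=C_4^2$. They lie in the three nonzero cosets of $2G$. If they all lie in one coset, some homomorphism $G\to C_4$ sends each of them to $\pm1$, and we take three with the same image. If a coset contains three or four of them, we take two of these with nonzero sum and one term from another coset. Otherwise there are terms $a,a'$ in one coset and terms $b,c$ in the other two. If $a=a'$, then $a\bdot a'\bdot b$ is zero-sum free. If $a\ne a'$, then one of $a\bdot b\bdot c$ and $a'\bdot b\bdot c$ is zero-sum free.
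\end{proof}

\section{Proof of Theorem \ref{thm:small}}\label{sec:small}

Throughout this section, $Q=C_n\oplus C_m$ with $n\ge m\ge1$ powers of $2$. We first bound the length of a reduced sequence over $Q$, and then apply the bounds to the coefficients of \eqref{eq:system} modulo $16$ and $32$.

\begin{proposition}\label{prop:reduced}
If $Q$ is nontrivial and $T$ is a reduced sequence over $Q$, then
\[
|T|\le n+2m-4.
\]
\end{proposition}

The proof is by induction on $|Q|$. The next lemma deals with the terms that are not primitive.

\begin{lemma}\label{lem:deep}
Let $m\ge2$, and assume Proposition~\ref{prop:reduced} for the proper subgroups of $Q$. Let $T$ be a reduced sequence over $Q$, and let $U\mid T_{2Q}$ be maximal subject to $P=\Pi(U)\ne0$. Put $u=|U|$ and $z=|T_{2Q}|-u$, and let $K$ be the subgroup generated by the $z$ remaining terms of $T_{2Q}$. Then $P$ is $K$-invariant, and
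\[
\deg P\le\dd(Q)-2u,
\qquad
\deg P\le\dd(Q)-u-z.
\]
\end{lemma}

\begin{proof}
By maximality, $(1+X^g)P=0$ for each remaining term $g$, so $P$ is $K$-invariant. The first inequality follows from \eqref{eq:olson}, and it implies the second if $z=0$. Let $z>0$, and write $K\cong C_{n'}\oplus C_{m'}$ with $n'\ge m'$.

Suppose that $m'\le2$. Then $z\le|T_K|\le n'+2m'-4\le\dd(K)$. Since $K\subset2Q$, it follows from \eqref{eq:olson} that $N_K\in I^{2\dd(K)}$. As $P$ is a multiple of $N_K$, we get $\deg P\le\dd(Q)-2z$. The average of this and the first inequality is the second inequality.

Suppose that $m'\ge4$. Then $K$ contains every element of $Q$ of order at most $4$. By \eqref{eq:invariant},
\[
\deg P\le\frac n4+\frac m4-2=\dd(Q)-\frac34(n+m).
\]
On the other hand, $u+z=|T_{2Q}|\le n/2+m-4\le\frac34(n+m)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reduced}]
Let $m=1$. Adjoin the terms of $T$ one at a time. Each term enlarges the set of subsequence sums, since otherwise it would stabilize that set. Thus $|T|+1\le|\Sigma(T)|\le n-1$.

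Let $m\ge2$, and suppose that $|T|\ge n+2m-3=\dd(Q)+m-1$. We show that $\Sigma(T)=Q$, which is a contradiction. A subgroup of index $2$ is isomorphic to $C_n\oplus C_{m/2}$ or, if $n>m$, to $C_{n/2}\oplus C_m$. By induction, the number of terms of $T$ outside it is at least $m+1$ in the first case and at least $n/2+1\ge m+1$ in the second.

Take $P$ from Lemma~\ref{lem:deep}, and let $B$ be the sequence of primitive terms of $T$. Then
\[
|B|=|T|-u-z\ge\deg P+m-1.
\]
If $\deg P\le m-1$, then $B$ completes $P$ by Lemma~\ref{lem:complete}(i) and (ii). Otherwise $B$ contains $m-1$ disjoint generating pairs, which we reserve. Multiply $P$ successively by $1+X^b$ for the unreserved terms $b$ of $B$, taking those of order less than $n$ first. Stop if the next factor would give zero. Let $P'\ne0$ be the product reached, and let $B'$ consist of the unused terms of $B$, including the reserved ones. Every factor lowers the degree, so
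\begin{equation}\label{eq:surplus}
|B'|\ge\deg P'+m-1.
\end{equation}
It suffices to show that $B'$ completes $P'$.

If all unreserved terms were used, then $\deg P'\le m-1$ by \eqref{eq:surplus}, and the reserved pairs complete $P'$. Otherwise we stopped at a term $b$, and $P'$ is $\langle b\rangle$-invariant. The cyclic group $Q/\langle b\rangle$ has order $c=nm/\ord(b)\le n$, and $\deg P'\le c-1$. If $\ord(b)=n$, then again $\deg P'\le m-1$.

Suppose that $\ord(b)<n$. Then $n>m$, and $M(b)\cong C_{n/2}\oplus C_m$ is the subgroup of all elements of order less than $n$. No term outside $M(b)$ has been used, so $B'$ has at least $n/2+1$ such terms. If $c\le n/2$, this number exceeds $\deg P'$. If $c=n$, then $\ord(b)=m$ and $|T_{\langle b\rangle}|\le m-2$, so by \eqref{eq:surplus} more than $\deg P'$ terms of $B'$ lie outside $\langle b\rangle$. In both cases Lemma~\ref{lem:complete}(iii) applies.
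\end{proof}

For $n=m$ we need a better bound. It comes from counting terms in cyclic subgroups as well as in subgroups of index $2$.

\begin{proposition}\label{prop:square}
Let $h\ge4$ be a power of $2$. If $T$ is a reduced sequence over $Q=C_{2h}^2$, then
\[
|T|\le5h-2.
\]
\end{proposition}

\begin{proof}
Otherwise we may assume that $|T|=5h-1$. Take $P$, $u$, $z$ and $K$ from Lemma~\ref{lem:deep}, let $B$ be the sequence of primitive terms, and put
\[
e=\deg P,
\qquad
\eta=|B|-e.
\]
Since $|B|=5h-1-u-z$ and $\dd(Q)=4h-2$, the lemma gives
\begin{equation}\label{eq:eta}
e\le4h-2-2u,
\qquad
\eta\ge h+1+u-z,
\qquad
\eta\ge h+1.
\end{equation}
By Proposition~\ref{prop:reduced}, a subgroup of index $2$ contains at most $4h-4$ terms of $T$, and $2Q$ contains at most $3h-4$. By Lemma~\ref{lem:complete}(i), we can therefore reserve $h-1$ disjoint generating pairs in $B$.

Let $\mathcal C$ be the set of cyclic subgroups of order $2h$ that contain $K$. Two distinct members of $\mathcal C$ have no primitive element in common. Each member contains at most $2h-2$ terms of $T$, and hence at most $2h-2-z$ terms of $B$.

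\emph{Step 1: thinning $B$.}
Call $C\in\mathcal C$ heavy if it contains more than $\eta$ terms of $B$. From each heavy subgroup delete unreserved terms until exactly $\eta$ terms remain. This is possible because $C$ contains at most $h-1$ reserved terms. We claim that the resulting subsequence $B_1\mid B$ satisfies
\begin{equation}\label{eq:thin}
|B_1|\ge\eta+\min\{e,2h-1\}.
\end{equation}
If no subgroup is heavy, then $|B_1|=\eta+e$. If exactly one is heavy, then
\[
|B_1|-\eta\ge|B|-(2h-2-z)=3h+1-u.
\]
This is at least $2h-1$ if $u\le h+2$, and otherwise it is at least $e$ by \eqref{eq:eta}. If exactly two are heavy, then by \eqref{eq:eta}
\[
|B_1|-\eta\ge\eta+|B|-2(2h-2-z)=\eta+h+3-u+z\ge2h+4.
\]
If at least three are heavy, then $|B_1|-\eta\ge2\eta\ge2h+2$. This proves \eqref{eq:thin}.

\emph{Step 2: completing $P$.}
Multiply $P$ successively by $1+X^b$, first for the deleted terms $b$ and then for the unreserved terms of $B_1$. Stop if the next factor would give zero. Let $P'$ be the product reached, and let $B'$ consist of the unused terms of $B$. Then $|B'|\ge\deg P'+\eta$. We show that $B'$ completes $P'$, which gives the contradiction $\Sigma(T)=Q$.

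If all unreserved terms were used, then $\deg P'\le2h-2-\eta<h-1$, and the reserved pairs complete $P'$. Otherwise we stopped at a term $b$, and $P'$ is invariant under $K+\langle b\rangle$. If $K\not\subset\langle b\rangle$, then the quotient by this subgroup is cyclic of order at most $h$. So $\deg P'\le h-1$, and the reserved pairs again suffice.

Suppose that $\langle b\rangle\in\mathcal C$. Then $\deg P'\le\min\{e,2h-1\}$, and $\langle b\rangle$ contains at most $\eta$ terms of $B_1$. By the order in which terms were used, either $B_1\mid B'$ or $B'\mid B_1$. The number of terms of $B'$ outside $\langle b\rangle$ is at least $|B_1|-\eta$ in the first case, and at least $|B'|-\eta$ in the second. By \eqref{eq:thin}, it is at least $\deg P'$ in both. Each reserved pair has a term outside $M(b)$, so Lemma~\ref{lem:complete}(iii) applies with $c=2h$.
\end{proof}

These bounds suffice in degree $8$. In degree $4$ we also need the following zero-sum statement.

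\begin{proposition}\label{prop:primitive}
Let $S$ be a sequence over $G=C_{16}^2$ with at least $4\ell+1$ terms outside each subgroup of index $2^\ell>1$. Then $S$ has a zero-sum subsequence containing a primitive term.
\end{proposition}

\begin{proof}
Let $A$ be the sequence of primitive terms of $S$, and let $K\subset2G$ be the stabilizer of $\Sigma(S_{2G})$. Write $Q=G/K\cong C_n\oplus C_m$, where $16\ge n\ge m\ge2$. The terms of $S_{2G}$ outside $K$ give a reduced sequence $T$ over $2Q$. Put
\[
t=|T|,
\qquad
\delta=4\log_2(nm)-\dd(Q).
\]
The hypothesis, applied to $K$, gives $|A|+t\ge\dd(Q)+\delta+1$.

We claim that there is a zero-sum free sequence $U$, whose terms are sums of disjoint subsequences of $T$, such that in $\F_2[Q]$
\begin{equation}\label{eq:weight}
\Pi(U)\in I^w\quad\text{for some }w\ge t-\delta.
\end{equation}
Assume this, and let $\bar A$ be the image of $A$ in $Q$. Then $\Pi(\bar A\bdot U)=0$ by \eqref{eq:olson}. The coefficient of $X^0$ shows that $\bar A\bdot U$ has an even number of zero-sum subsequences, so it has a nonempty one. This subsequence must meet $\bar A$. Hence there is a nonempty $A'\mid A$ with
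\[
-\sigma(A')\in\Sigma(S_{2G})+K=\Sigma(S_{2G}),
\]
and the proposition follows.

To prove the claim, we apply Propositions~\ref{prop:reduced} and \ref{prop:square} to $2Q$. They give the following bounds.
\[
\begin{array}{ccccccc}
\toprule
&n=2&n\in\{4,8\}&C_{16}\oplus C_2&C_{16}\oplus C_4&C_{16}\oplus C_8&C_{16}^2\\
\midrule
t&0&\le8&\le6&\le8&\le12&\le18\\
\delta&6&\ge8&4&6&6&2\\
\bottomrule
\end{array}
\]
If $t\le\delta$, take $U$ empty. If $0<t-\delta\le2$, take one term of $T$, with $w=2$. If $Q\cong C_{16}\oplus C_8$ and $t\ge9$, take three terms by Lemma~\ref{lem:free}(ii), with $w=6$.

There remains the case $Q=G$. The terms of $T$ have order $4$ or $8$, and those of order $8$ lie in the three nonzero cosets of $4G$ in $2G$. Suppose that $g_1,g_2,g_3$ lie in the same such coset. Their three pairwise sums lie in $4G$ and add up to $2(g_1+g_2+g_3)$, which has order $4$. So one of these sums has order $4$. We may therefore remove disjoint pairs with sums of order $4$ until each occupied coset retains one or two terms.

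Let $V$ consist of these pair sums and the terms of $T$ of order $4$. Let $c\le3$ be the number of occupied cosets, and put $r=\min\{c,2\}$. Then
\[
t\le2c+2|V|\le2r+2|V|+2.
\]
By Lemma~\ref{lem:free}, applied in $4G\cong C_4^2$, the sequence $V$ has a zero-sum free subsequence of length $y=\min\{3,\lceil|V|/2\rceil\}$. Adjoin $r$ of the retained terms, taken from distinct cosets. The resulting sequence $U$ is zero-sum free, and $\Pi(U)\in I^w$ with $w=2r+4y$.

If $|V|\le6$, then $w\ge2r+2|V|\ge t-2$. Let $|V|\ge7$, so that $w=2r+12$. If $r=2$, then $w=16\ge t-2$. If $r\le1$, then $T$ lies in a subgroup isomorphic to $C_8\oplus C_4$, and $t\le12\le w$. This proves \eqref{eq:weight}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Let $k\in\{4,8\}$ and $s=2k^2+1$, and assume \eqref{eq:normal}. Here $q=4k$ divides $2^k$, so \eqref{eq:normal} applies to all proper subgroups of $G=L/qL$.

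\emph{Degree $8$.}
No subgroup of index $2$ contains all the $\ba_i$, so we may assume that $\ba_1,\ba_2$ is a basis of $L$. Let $S$ be the sequence of the images of $\ba_3,\ldots,\ba_s$ in $G=C_{32}^2$, and let $K$ be the stabilizer of $\Sigma(S)$. Suppose that $K\ne G$, and write $G/K\cong C_{2^\alpha}\oplus C_{2^\beta}$ with $1\le\alpha\le5$ and $0\le\beta\le\alpha$. By \eqref{eq:normal}, there is a reduced sequence over $G/K$ of length at least $8(\alpha+\beta)-1$. If $\beta\le4$, this contradicts Proposition~\ref{prop:reduced}, because $2^\alpha\le8\alpha$ and $2^{\beta+1}\le8\beta+2$. If $\beta=5$, the length is at least $79$, while Proposition~\ref{prop:square} allows at most $78$.

Hence $\Sigma(S)=G$. There are therefore $J\subset\{3,\ldots,s\}$ and $y_1,y_2\in\Z_2$ with
\[
(1+32y_1)\ba_1+(1+32y_2)\ba_2+\sum_{i\in J}\ba_i=0.
\]
All coefficients are eighth powers by Lemma~\ref{lem:powers}.

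\emph{Degree $4$.}
By Proposition~\ref{prop:primitive}, after renumbering there is a set $J$ with
\[
1\in J,\qquad \ba_1\notin2L,\qquad \sum_{i\in J}\ba_i\in16L.
\]
This solution modulo $16$ may be singular, so we lift it directly. Choose a basis of $L$ in which $\ba_1=(1,0)$, and write $\ba_i=(a_i,b_i)$.

The subsequence sums of $b_2,\ldots,b_s$ cover $\Z/16\Z$. Otherwise their stabilizer has index $2^\ell$ with $1\le\ell\le4$. Then \eqref{eq:normal} gives a reduced sequence over $C_{2^\ell}$ of length at least $4\ell+1>2^\ell-2$, contrary to Proposition~\ref{prop:reduced}.

For $i\ge2$ put $\varepsilon_{i0}=1$ if $i\in J$, and $\varepsilon_{i0}=0$ otherwise. Then $\sum_{i\ge2}b_i\varepsilon_{i0}\equiv0\pmod{16}$. By the previous paragraph, we can choose digits $\varepsilon_{ij}\in\{0,1\}$ for $j=1,2,\ldots$ in turn, so that the numbers
\[
u_i=\sum_{j\ge0}\varepsilon_{ij}16^j\qquad(2\le i\le s)
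\]
satisfy $\sum_{i\ge2}b_iu_i=0$. Each $u_i$ is zero or lies in $16^j(1+16\Z_2)$ for some $j$. Finally put $u_1=-\sum_{i\ge2}a_iu_i$. Then $u_1\equiv1\pmod{16}$ and $\sum_iu_i\ba_i=0$. By Lemma~\ref{lem:powers}, all the $u_i$ are fourth powers.
\end{proof}

\section{Proof of Theorem \ref{thm:general}}\label{sec:general}

Let $(p,k)\ne(2,2)$, so that $q$ divides $p^k$. We write $\mu_n$ for the group of $n$-th roots of unity in $\overline{\Q}_p$. Put
\[
t=\frac{p-1}{\gcd(k,p-1)}.
\]
The group $\mu_t$ consists of the $k$-th powers of the elements of $\mu_{p-1}\subset\Z_p$. For $\zeta\in\mu_q$ and $\lambda>0$ define
\[
g(\zeta)=1-\frac1t\sum_{\omega\in\mu_t}\zeta^\omega,
\qquad
E(\lambda)=\frac1q\sum_{\zeta\in\mu_q}|g(\zeta)|_p^\lambda.
\]
When $p=2$ we simply have $g(\zeta)=1-\zeta$.

\begin{proposition}\label{prop:moment}
If \eqref{eq:system} has no nontrivial solution, then for every $\lambda>0$,
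\begin{equation}\label{eq:moment}
E(\lambda)^s\,p^{(1+\lambda)Rk}\ge1.
\end{equation}
\end{proposition}

\begin{proof}
We may assume that all $\ba_i\in\Z_p^R$. By compactness there is an integer $c\ge1$ such that $\sum_i\ba_ix_i^k\not\equiv0\pmod{p^c}$ for all $\bx\in\Z_p^s\setminus p\Z_p^s$. Let $n\ge1$ and $N=kn+c$. By homogeneity,
\begin{equation}\label{eq:aniso}
\sum_i\ba_ix_i^k\not\equiv0\pmod{p^N}
\qquad\text{if }\bx\in\Z_p^s\text{ and }\min_iv(x_i)<n.
\end{equation}

\emph{Step 1: the twists.}
For each $1\le i\le s$, each $0\le j<n$ and each $y\in\mu_{p^N}$, choose a $q$-th root $\rho_{ij}(y)$ of $y$. For $z\in\mu_{p^N}$ put
\[
\theta_{ij}(z)=\frac{z^{p^{kj}}}{\rho_{ij}\bigl(z^{qp^{kj}}\bigr)}\in\mu_q,
\qquad
f_i(z)=\prod_{j=0}^{n-1}g\bigl(\theta_{ij}(z)\bigr).
\]
Let $D_j$ be the set of positive integers in $p^{kj}\mu_t(1+q\Z_p)$. By Lemma~\ref{lem:powers}, every element of $D_j$ has the form $x^k$ with $x\in\Z_p$ and $v(x)=j$.

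Let $\omega\in\mu_t$, and let $w\equiv\omega\pmod q$ be a positive integer. By interpolation, the function $y\mapsto\rho_{ij}(y)^{-w}$ is given by a polynomial over $\overline{\Q}_p$. Its coefficients need not be integral. Hence $\theta_{ij}(z)^\omega=\theta_{ij}(z)^w$ is a linear combination of powers $z^u$ with $u\in D_j$. Since $q$ divides $p^k$, we have $D_j+D_{j'}\subset D_j$ for $j<j'$. Multiplying out, we obtain a finite expansion
\begin{equation}\label{eq:expansion}
f_i(z)=1+\sum_{u\in D_0\cup\cdots\cup D_{n-1}}c_{iu}z^u
\qquad(z\in\mu_{p^N}).
\end{equation}

\emph{Step 2: an exact identity.}
Let $\chi$ run over the $p^{NR}$ homomorphisms $(\Z/p^N\Z)^R\to\mu_{p^N}$, and put
\[
F(\chi)=\prod_{i=1}^sf_i\bigl(\chi(\ba_i)\bigr).
\]
By \eqref{eq:expansion}, $F(\chi)-1$ is a linear combination, with coefficients independent of $\chi$, of values $\chi\bigl(\sum_i\ba_ix_i^k\bigr)$ with $\bx\in\Z_p^s$ and $\min_iv(x_i)<n$. By \eqref{eq:aniso} and orthogonality,
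\[
\sum_\chi F(\chi)=p^{NR}.
\]
The ultrametric inequality now gives, for every choice of the roots $\rho_{ij}(y)$,
\begin{equation}\label{eq:ultra}
p^{-NR\lambda}\le\max_\chi|F(\chi)|_p^\lambda\le\sum_\chi|F(\chi)|_p^\lambda.
\end{equation}

\emph{Step 3: averaging.}
Choose all the roots $\rho_{ij}(y)$ independently and uniformly at random. For fixed $\chi$, the $sn$ elements $\theta_{ij}(\chi(\ba_i))$ are independent and uniformly distributed in $\mu_q$. So $|F(\chi)|_p^\lambda$ has mean $E(\lambda)^{sn}$, and \eqref{eq:ultra} yields
\[
1\le E(\lambda)^{sn}\,p^{(1+\lambda)R(kn+c)}.
\]
Take $n$-th roots and let $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Suppose that \eqref{eq:system} has no nontrivial solution. We must show that $s\le Rk^2$.

Let $\zeta=1+\pi\in\mu_q$. Then $v(\pi)\ge1/\varphi(q)$, where $\varphi$ is Euler's function, and $\zeta^\omega=\sum_{j\ge0}\binom\omega j\pi^j$ with $\binom\omega j\in\Z_p$. For $1\le j<t$, the polynomial $\binom Xj$ has degree less than $t$ and no constant term, so its sum over $\mu_t$ vanishes. As $t$ is a $p$-adic unit, it follows that $v(g(\zeta))\ge t/\varphi(q)$. Thus $E(\lambda)\le p^{-\lambda t/\varphi(q)}$. Letting $\lambda\to\infty$ in \eqref{eq:moment}, we obtain
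\[
s\le\frac{Rk\varphi(q)}t.
\]
If $q=p^{\tau+1}$, then $\varphi(q)/t=p^\tau\gcd(k,p-1)$, which divides $k$. If $p=2$ and $\tau\ge1$, then $\varphi(q)/t=2^{\tau+1}$, which is less than $k$ unless $k=2^\tau$.

It remains to treat $p=2$ and $k=2^\tau\ge16$. Here $q=4k$, and we take $\lambda=4$. For $0\le i\le\tau+1$, the group $\mu_q$ has $2^i$ elements $\zeta$ of order $2^{i+1}$, and these satisfy $v(1-\zeta)=2^{-i}$. Therefore
\[
E(4)=1-\frac{\Delta}{4k},
\qquad
\Delta=1+\sum_{i=0}^{\tau+1}2^i\bigl(1-2^{-4/2^i}\bigr).
\]
All summands are positive, and those with $i=0,\ldots,6$ are at least
\[
0.93,\quad1.5,\quad2,\quad2.34,\quad2.54,\quad2.65,\quad2.71.
\]
If $k=16$, then $\Delta>12.8$, so $E(4)^k<(4/5)^{16}<2^{-5}$. If $k\ge32$, then $\Delta>15$, so $E(4)^k<e^{-15/4}<2^{-5}$. In both cases \eqref{eq:moment} gives
\[
1\le E(4)^s\,2^{5Rk}<2^{5(Rk-s/k)},
\]
and hence $s<Rk^2$.
\end{proof}

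\begin{proof}[Proof of Theorem~\ref{thm:pairs}]
For $p=2$ and $k\in\{4,8\}$, apply Theorem~\ref{thm:small}. For $p=k=2$, apply Theorem~\ref{thm:demyanov}. All other cases follow from Theorem~\ref{thm:general} with $R=2$.
\end{proof}

\end{document}
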